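\documentclass{amsart}
\usepackage{amssymb,mathrsfs,enumerate}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\calO}{\mathcal O}
\newcommand{\calG}{\mathcal G}
\newcommand{\calN}{\mathcal N}
\newcommand{\scrC}{\mathscr C}
\newcommand{\gra}{\mathfrak a}
\newcommand{\grg}{\mathfrak g}
\newcommand{\grp}{\mathfrak p}
\newcommand{\grt}{\mathfrak t}
\newcommand{\wt}{\widetilde}
\newcommand{\abs}[1]{\lvert #1\rvert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
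\newtheorem{notn}[thm]{Notation}
\numberwithin{equation}{section}

\title[Spectrally rigid arithmetic manifolds]{On spectrally rigid
arithmetic manifolds and type numbers of congruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we show that every commensurability class of closed
arithmetic locally symmetric spaces of rank one contains infinitely
many manifolds that are determined within the class by their Laplace
spectrum. For real hyperbolic spaces of even dimension, for
quaternionic hyperbolic spaces, for ball quotients of the first type,
and in several further cases, they are determined among all closed
quotients of the same symmetric space. This extends a theorem of Katz
and McReynolds on surfaces attached to quaternion algebras of type
number one. We recover the volumes of the $p$-adic closures of a lattice
from Gauss sums over its closed geodesics, and choose a level whose
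Picard group acts transitively on the class set. The same method shows
that every closed congruence hyperbolic surface has a spectrally rigid
finite cover.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

In all that follows $X$ stands for a symmetric space of noncompact type
and rank one, and $\calG$ for the identity component of its isometry
group. An \emph{$X$-manifold} is a quotient $\Gamma\backslash X$ by a
torsion-free cocompact lattice $\Gamma\subset\calG$. It is called
\emph{spectrally rigid} if it is isometric to every $X$-manifold with
the same Laplace spectrum on functions. Wolpert \cite{wolpert} proved
that a generic hyperbolic surface is spectrally rigid. The first
surfaces that are not were found by Vign\'eras \cite{vigneras}, and they
are arithmetic. Let $B$ be a quaternion division algebra over a totally
real field $k$, split at exactly one real place. The maximal orders of
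$B$ are all locally conjugate, and they fall into
\begin{equation}\label{eq:type}
 t(B)=\bigl|\Cl_B/\langle \Cl_B^2,\ [\grp]:\grp\text{ ramified in }B
 \rangle\bigr|
\end{equation}
conjugacy classes, or \emph{types}. Here $\Cl_B$ is the ray class group
of $k$ modulo the real places ramified in $B$. Orders of different types
often give isospectral surfaces that are not isometric.

For a maximal order $\calO$ and a nonzero ideal $\gra\subseteq O_k$, let
$X_\calO(\gra)$ be the quotient of the hyperbolic plane by the principal
congruence subgroup of level $\gra$ in $\calO^1$. Katz and McReynolds
\cite{katz-mcr} recently obtained the following converse.

\begin{thm}[Katz--McReynolds]\label{thm:KM}
Suppose that $X_\calO(\gra)$ has no cone points, that no prime factor of
$\gra$ ramifies in $B$, and that each dyadic $\grp\mid\gra$ satisfies
$e(\grp|2)=1$ or $v_\grp(\gra)\le e(\grp|2)$. Then every closed
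orientable manifold isospectral to $X_\calO(\gra)$ is isometric to
$X_{\calO'}(\gra)$ for some maximal order $\calO'$. In particular,
$X_\calO(\gra)$ is spectrally rigid if $t(B)=1$.
\end{thm}

They prove the same in dimension three under an added hypothesis on
complex lengths. Their theorem leaves open whether spectrally rigid
manifolds occur in \emph{every} arithmetic commensurability class, even
for surfaces, and it does not apply in higher dimension. Isospectral
pairs, by contrast, are known to be abundant \cite{mcreynolds}.

Fix a commensurability class $\scrC$ of arithmetic $X$-manifolds, and let
$G$ be the adjoint $\Q$-simple group that defines it. Put
$G(\Q)^+=G(\Q)\cap G(\R)^0$. Let $S$ be a finite set of primes outside
which $G$ has a semisimple integral model, and let $N\ge1$ be prime to
$S$. For $p\in S$, choose a maximal pro-$p$ subgroup $P_p$ of $G(\Q_p)$.
For $p\notin S$, let $K_p(N)$ be the kernel of reduction modulo $N$ on
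$K_p=G(\Z_p)$. We define
\begin{equation}\label{eq:MSN}
 \Gamma(S,N)=G(\Q)^+\cap\Bigl(\prod_{p\in S}P_p\times
 \prod_{p\notin S}K_p(N)\Bigr),\qquad M(S,N)=\Gamma(S,N)\backslash X.
\end{equation}
A real or complex hyperbolic class is said to be of the \emph{first type}
if it is defined by a quadratic form, or by a hermitian form over a
CM-field.

\begin{thm}\label{thm:main}
There is a finite set of primes $S_0$, depending only on $\scrC$, such
that the following hold for every finite $S\supseteq S_0$ and every $N$
prime to $S$.

\textup{(1)} The space $M(S,N)$ is a manifold in $\scrC$, and every member
of $\scrC$ isospectral to it is isometric to it.

\textup{(2)} The manifold $M(S,N)$ is spectrally rigid in each of these
cases:
\begin{enumerate}[\quad\upshape(a)]
\item $X$ is real hyperbolic of dimension $n\ne3$ with
 $n\not\equiv1\pmod 4$;
\item $X$ is quaternionic or octonionic hyperbolic;
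\item $X$ is complex hyperbolic, or real hyperbolic of dimension
 $n\equiv1\pmod4$, and $\scrC$ is of the first type.
\end{enumerate}

\textup{(3)} If $X$ is real hyperbolic $3$-space, then $M(S,N)$ is
determined by its spectrum among all arithmetic $X$-manifolds.
\end{thm}

As $N$ varies, this gives infinitely many manifolds in $\scrC$. No
assumption is made on class numbers or type numbers. In low dimension we
can also treat arbitrary depth at the small primes. Recall that an
arithmetic hyperbolic manifold of dimension $2$ or $3$ is called
\emph{congruence} if its fundamental group contains the image of a
principal congruence subgroup of some $\calO^1$.

\begin{thm}\label{thm:covers}
Every closed orientable congruence hyperbolic surface has a spectrally
rigid finite cover. Every closed orientable congruence hyperbolic
$3$-manifold has a finite cover that is determined by its Laplace
spectrum among closed orientable arithmetic hyperbolic $3$-manifolds.
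\end{thm}

Constant curvature is a spectral invariant in dimension at most five
\cite{tanno}. So our hyperbolic surfaces and real hyperbolic
$4$-manifolds are determined among all closed orientable Riemannian
manifolds. We do not know whether Theorem~\ref{thm:covers} extends to
noncongruence manifolds or to higher dimension.

The outline of the argument is that of \cite{katz-mcr}: one conjugates an
isospectral lattice into the given level one prime at a time, and then
compares covolumes. The local step there relies on trace identities in
$\mathrm{SL}_2$. In their place we use Gauss sums, which recover the
volume of each $p$-adic closure, and a characterization of Chevalley
lattices. It then remains to remove the ambiguity measured by
\eqref{eq:type}. For this we regard types as the orbits of a Picard group
acting on a class set, as is done for quaternion orders in
\cite[Section~2]{xue-yu}, and we show that the groups $P_p$ make this
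action transitive.

The paper is arranged in the following way. Section~\ref{sec:prelim}
attaches $p$-adic measures to the spectrum. The Picard group action is
studied in Section~\ref{sec:picard}. We determine the $p$-adic closures
and prove Theorem~\ref{thm:main} in Section~\ref{sec:closures}, and
Section~\ref{sec:covers} is devoted to Theorem~\ref{thm:covers}.

\section{Preliminaries on closed geodesics}\label{sec:prelim}

Let $\pi:\wt G\to G$ be the simply connected cover, $Z$ its kernel, and
$W$ the absolute Weyl group. The group $G(\R)^0$ is the product of $\calG$
and a compact group. Projection identifies $G(\Q)^+$ with the
commensurator in $\calG$ of an arithmetic subgroup of $G$ \cite{borel}.
Thus every member of $\scrC$ is isometric to $\Gamma\backslash X$ for a
torsion-free arithmetic group $\Gamma\subset G(\Q)^+$, and we only
consider such $\Gamma$. The whole group $G(\Q)$ acts on $X$ by
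isometries.

We use strong approximation for $\wt G$, weak approximation for $G$, and
the finiteness of class numbers \cite[Chapters~5 and~7]{pla-rap}. Since
$\wt G(\R)$ is connected, we have $\pi(\wt G(\Q))\subseteq G(\Q)^+$. The
closure $\Gamma_p$ of $\Gamma$ in $G(\Q_p)$ is compact and open.

Every $1\ne\gamma\in\Gamma$ translates along an axis by a length
$\ell(\gamma)>0$. Choose a maximal torus $T$ of $G_\C$ containing $\gamma$
and the transvections along this axis, and let $\omega$ be the sum of the
roots expanded by $\gamma$. The rotational part of $\gamma$ preserves
orientation, so
\begin{equation}\label{eq:norm}
 \omega(\gamma)=e^{h\ell(\gamma)},
\end{equation}
where $h$ is the volume entropy of $X$. The $W$-orbit of $\omega$ does not
depend on $\gamma$ or $\Gamma$.

\begin{notn}
Let $\Omega\subset X^*(T)$ be the orbit of $\omega$ under the group
generated by $W$ and the Galois action on the based root datum. Define
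class functions on $G$ by their restrictions to $T$:
\begin{equation}\label{eq:Phi}
 \Phi_g(x)=\prod_{\beta\in\Omega}(x-\beta(g)),\qquad
 \varphi(g)=\sum_{\beta\in\Omega}(\beta(g)-1).
\end{equation}
They are defined over $\Q$. For a compact open subgroup
$V\subset G(\Q_p)$, let $\nu_V$ be the image under $g\mapsto\Phi_g$ of the
Haar probability measure of $V$. It is a measure on the monic polynomials
of degree $\abs\Omega$ over $\Z_p$, with support $\Phi(V)$.
\end{notn}

The Galois group permutes the simple factors of $G$ transitively. By
invariance, the following identities hold on the Lie algebra $\grt$ of
$T$, where $\kappa$ is the Killing form:
\begin{equation}\label{eq:killing}
 \sum_{\beta\in\Omega}d\beta=0,\qquad
 \sum_{\beta\in\Omega}(d\beta)^2=c\,\kappa\quad\text{with }c\in\Q_{>0}.
\end{equation}
In particular, $\Omega$ spans a subgroup of finite index in $X^*(T)$.
Moreover, every root $\alpha$ has a nonzero integer multiple of the form
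$\beta-s_\alpha\beta$ with $\beta\in\Omega$. So an element at which the
members of $\Omega$ take distinct values is regular semisimple.

We say that $\gamma\in\Gamma$ is \emph{generic} if the $\beta(\gamma)$ are
distinct and the Galois group acts on the characters of the maximal torus
containing $\gamma$ through a group that contains $W$. In this case
$\Phi_\gamma$ is irreducible over $\Q$. The sieve in the next lemma is a
familiar one; see \cite{pra-rap,jkz}.

\begin{lem}\label{lem:generic}
For every $\epsilon>0$ there is a finite quotient of $\Gamma$ in which the
image of the nongeneric elements has proportion less than $\epsilon$. In
particular, every coset of a subgroup of finite index contains a generic
element.
\end{lem}

\begin{proof}
Choose an arithmetic group $\Delta\subset\wt G(\Q)$ such that
$\pi(\Delta)$ is normal of finite index in $\Gamma$. By strong
approximation, $\Delta$ surjects onto $\prod_{p\in R}\wt G(\F_p)$ for every
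finite set $R$ of large primes. We take primes at which $G$ splits.

Fix a coset $g\pi(\Delta)$ and a conjugacy class $C$ of $W$. Consider the
$x\in\wt G(\F_p)$ such that the $\beta(g\pi(x))$ are distinct and Frobenius
acts on the torus of $g\pi(x)$ through $C$. As $g$ lifts to
$\wt G(\overline\F_p)$, this family of tori has geometric monodromy group
$W$. By the Chebotarev theorem over finite fields, such $x$ have
proportion $\abs C/\abs W+O(p^{-1/2})$. Hence the proportion of the coset
that fails this condition at every $p\in R$ is at most
$(1-1/(2\abs W))^{\abs R}$. If an element satisfies it for each $C$ at some
$p\in R$, then its Galois image meets every conjugacy class of $W$. By
Jordan's lemma that image contains $W$. Now let $\abs R$ grow.
\end{proof}

\begin{prop}\label{prop:measure}
Suppose that $\Gamma\backslash X$ and $\Gamma'\backslash X$ are isospectral
members of $\scrC$. Then they have the same volume and the same set of
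lengths, and $\nu_{\Gamma_p}=\nu_{\Gamma'_p}$ for every prime $p$.
\end{prop}

\begin{proof}
The volumes agree by Weyl's law. The wave trace formula \cite{dg} shows
that the spectrum determines the function
\[
 m(\ell)=\frac{e^{h\ell/2}}{\ell}\sum_{\ell(\gamma)=\ell}
 \frac{\ell(\gamma_0)}{\abs{\det(1-\mathcal P_\gamma)}^{1/2}}.
\]
Here the sum runs over conjugacy classes, $\gamma_0$ is the primitive root
of $\gamma$, and $\mathcal P_\gamma$ is the linearized Poincar\'e map. All
terms are positive, so $m$ determines the set of lengths. As
$\ell\to\infty$, a primitive class contributes $1+o(1)$ to $m(\ell)$.
Proper powers contribute $O(1)$ each and have density zero.

Let $f$ be a locally constant function on the monic polynomials of degree
$\abs\Omega$ over $\Z_p$. If $e^{h\ell}$ is an algebraic integer of degree
$\abs\Omega$, let $f^*(\ell)$ be the value of $f$ at its minimal
polynomial, and otherwise put $f^*(\ell)=0$. By \eqref{eq:norm}, we have
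$f^*(\ell(\gamma))=f(\Phi_\gamma)$ for generic $\gamma$. Primitive classes,
ordered by length, are equidistributed in every finite quotient of
$\Gamma$ \cite{parry-pollicott}. The function
$\gamma\mapsto f(\Phi_\gamma)$ factors through such a quotient, and the
nongeneric classes have density zero by Lemma~\ref{lem:generic}. Therefore
\[
 \lim_{L\to\infty}\frac{\sum_{\ell\le L}m(\ell)f^*(\ell)}
 {\sum_{\ell\le L}m(\ell)}=\int f\,d\nu_{\Gamma_p}.
\]
The left side is the same for $\Gamma$ and $\Gamma'$.
\end{proof}

\begin{notn}\label{notn:good}
We fix a finite set of primes $\Sigma_0$ such that $G$ extends to a
semisimple group scheme away from $\Sigma_0$, and such that every
$p\notin\Sigma_0$ satisfies the following conditions. Each of them excludes
only finitely many primes.
\begin{enumerate}[(i)]
\item The prime $p$ exceeds $\dim G$, $\abs W\abs Z^2$ and $\abs\Omega^2$,
 and does not divide the index of $\Z\Omega$ in $X^*(T)$.
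\item The members of $\Omega$ are distinct modulo $p$, and nonproportional
 roots remain nonproportional modulo $p$.
\item The form $\kappa$ is unimodular on the $\Z_p$-Lie algebra $\grg_0$
 of $G$.
\item A fixed system $I_1,\dots,I_r$ of basic invariants of the split Lie
 algebra has $p$-integral coefficients, and its Jacobian on $\grt$ is a
 $p$-adic unit times the product of the positive roots.
\end{enumerate}
For $p\notin\Sigma_0$ we write $\wt K_p=\wt G(\Z_p)$. For $p\in\Sigma_0$ we
let $K_p$ be any compact open subgroup of $G(\Q_p)$.
\end{notn}

\section{Picard group action for pro-$p$ levels}\label{sec:picard}

Let $U=\prod_pU_p$ be a compact open subgroup of $G(\A_f)$, with normalizer
$\calN(U)$, and put $\Gamma(U)=G(\Q)^+\cap U$. The group
$\Pic(U):=\calN(U)/U$ acts on the finite class set
\[
 \Cl(U):=G(\Q)\backslash G(\A_f)/U
\]
by right multiplication. Its orbits correspond to the $G(\Q)$-conjugacy
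classes among the adelic conjugates of $U$. We call their number the
\emph{type number} $t(U)$. The goal of this section is to find levels with
$t(U)=1$. Our reference for buildings is \cite{tits}.

Fix a chamber in the building of $G(\Q_p)$. Its stabilizer is a compact
open subgroup. Let $P_p$ be a Sylow pro-$p$ subgroup of this stabilizer;
it is again open.

\begin{lem}\label{lem:sylow}
\textup{(i)} Every pro-$p$ subgroup of $G(\Q_p)$ is conjugate to a subgroup
of $P_p$.

\textup{(ii)} We have $G(\Q_p)=\pi(\wt G(\Q_p))\,\calN(P_p)$.
\end{lem}

\begin{proof}
Let $H$ be a subgroup of $G(\Q_p)$ containing $\pi(\wt G(\Q_p))$ and $P_p$,
and let $V\subseteq H$ be a pro-$p$ subgroup. Being compact, $V$ fixes a
point of the building. The chambers whose closures contain this point
correspond to the Borel subgroups of a reductive group over $\F_p$. Their
number is $1$ modulo $p$, so $V$ stabilizes one of them. The group
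$\wt G(\Q_p)$ is transitive on chambers. By Sylow's theorem for profinite
groups, $V$ is therefore $H$-conjugate to a subgroup of $P_p$. The choice
$H=G(\Q_p)$ gives (i).

Now take $H=\pi(\wt G(\Q_p))P_p$. It is normal in $G(\Q_p)$, because the
cokernel of $\pi$ embeds in the abelian group $H^1(\Q_p,Z)$. For
$g\in G(\Q_p)$, some $H$-conjugate of $gP_pg^{-1}$ is thus contained in
$P_p$. The two groups have the same volume and so are equal. This proves
(ii).
\end{proof}

By (i), the maximal pro-$p$ subgroups are the conjugates of $P_p$, in
agreement with the notation of the introduction. If $p\notin\Sigma_0$, then
$P_p\subset\pi(\wt G(\Q_p))$ fixes its chamber pointwise, and we may choose
$P_p\subset K_p$.

\begin{prop}\label{prop:type}
Let $\Sigma$ be a finite set of primes, possibly empty, and let
$U_\Sigma=\prod_{p\in\Sigma}U_p$ be a product of compact open subgroups.
There is a finite set $S_0$, disjoint from $\Sigma$ and with
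$\Sigma\cup S_0\supseteq\Sigma_0$, that has the following property. If
$S\supseteq S_0$ is finite and disjoint from $\Sigma$, and $N$ is prime to
$\Sigma\cup S$, then the group
\begin{equation}\label{eq:U}
 U=U_\Sigma\times\prod_{p\in S}P_p\times\prod_{p\notin\Sigma\cup S}K_p(N)
\end{equation}
has $t(U)=1$, and $\Gamma(U)$ is torsion-free.
\end{prop}

\begin{proof}
Put $U^0=U_\Sigma\times\prod_{p\notin\Sigma}K_p$. By weak approximation, the
finitely many classes in $\Cl(U^0)$ have representatives that are trivial
at $\Sigma$. We may also take them to be trivial outside a finite set
$S_0$ disjoint from $\Sigma$. Enlarge $S_0$ so that it contains
$\Sigma_0\setminus\Sigma$ and has at least two elements.

For $S\supseteq S_0$, every $g\in G(\A_f)$ can now be written as
$g=\gamma g_Su$ with
\[
 \gamma\in G(\Q),\qquad g_S\in\prod_{p\in S}G(\Q_p),\qquad
 u\in U_\Sigma\times\prod_{p\notin\Sigma\cup S}K_p\subseteq\calN(U).
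\]
Lemma~\ref{lem:sylow}(ii) gives $g_S=\pi(x)n$ with $x\in\wt G(\A_f)$ and
$n\in\calN(U)$. By strong approximation,
$x\in\wt G(\Q)\pi^{-1}(U)$. Hence $g\in G(\Q)\calN(U)$, that is, $\Pic(U)$
acts transitively on $\Cl(U)$.

A torsion element of $\Gamma(U)$ has $p$-power order for two different
primes $p\in S$, so it is trivial.
\end{proof}

\begin{cor}\label{cor:conj}
Let $U$ be as in \eqref{eq:U}, and let $\Gamma'\subset G(\Q)^+$ be an
arithmetic group. If $\Gamma'_p$ is conjugate to a subgroup of $U_p$ for
every $p$, then $\Gamma'$ is $G(\Q)$-conjugate to a subgroup of
$\Gamma(U)$.
\end{cor}

\begin{proof}
We have $\Gamma'_p\subseteq U_p$ for almost all $p$. So
$\Gamma'\subset gUg^{-1}$ for some $g\in G(\A_f)$. Since $t(U)=1$, we may
take $g\in G(\Q)$.
\end{proof}

\section{Calculation of $p$-adic closures}\label{sec:closures}

In this section we fix a prime $p$ and a Haar measure on $G(\Q_p)$, and
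ask what the measure $\nu_V$ says about $V$. We first show that it
determines the volume of $V$. This is close to the principle, used by
Kottwitz \cite{kottwitz}, that the stable orbital integrals of a function
determine its value at the identity. We give a direct proof by stationary
phase.

Let $Y=\{g\in G\mid\Phi_g=\Phi_1\}$. For a semisimple element $s$, write
$G_s$ for its connected centralizer and $\grg_s$ for the Lie algebra of
$G_s$.

\begin{lem}\label{lem:critical}
The critical points of $\varphi$ that lie in $Y$ are exactly the semisimple
elements of $Y$. At such a point $s$, the Hessian of $\varphi$ has rank
$\dim G_s$, and its kernel is the tangent space of the conjugacy class of
$s$.
\end{lem}

\begin{proof}
We work over an algebraic closure. Let $s\in Y\cap T$. Then $\beta(s)=1$
for all $\beta\in\Omega$, so the class function
$\varphi_s(y)=\varphi(sy)$ on $G_s$ restricts to $\sum(\beta-1)$ on $T$.
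Invariant linear and quadratic forms on $\grg_s$ are determined by their
restrictions to $\grt$. By \eqref{eq:killing}, the identity is a critical
point of $\varphi_s$ with Hessian $c\kappa|_{\grg_s}$, which is
nondegenerate. The coset $sG_s$ is transversal to the conjugacy class of
$s$, and $\varphi$ is invariant under conjugation. This proves the
assertions at $s$.

Any other point of $Y$ has Jordan decomposition $su$ with $s\in Y$ and
$1\ne u\in G_s$. If $su$ were critical for $\varphi$, then the whole
$G_s$-conjugacy class of $u$ would be critical for $\varphi_s$. The closure
of this class contains $1$. But a nondegenerate critical point is isolated.
\end{proof}

\begin{prop}\label{prop:volume}
Let $V$ and $V'$ be compact open subgroups of $G(\Q_p)$. If
$\nu_V=\nu_{V'}$, then $\vol V=\vol V'$.
\end{prop}

\begin{proof}
Let $s\in Y(\Q_p)$ be semisimple and put $d=\dim G_s$. By
Lemma~\ref{lem:critical} and the Morse lemma with parameters, there are
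analytic coordinates $(y,z)$ near $s$ in which $\varphi=Q(y)$, a
nondegenerate quadratic form in $d$ variables, and in which the conjugacy
class of $s$ is given by $y=0$. Thus every point of $Y(\Q_p)$ has a
neighborhood containing no critical point outside $Y$. By compactness,
there is a compact open neighborhood $\mathcal B$ of $\Phi_1$ such that all
critical points $g\in V\cup V'$ with $\Phi_g\in\mathcal B$ lie in $Y$.

Let $\psi$ be a nontrivial additive character of $\Q_p$. Since $\varphi(g)$
is a function of $\Phi_g$, the measure $\nu_V$ determines the Gauss sums
\[
 J_V(j)=\frac1{\vol V}\int_{g\in V,\ \Phi_g\in\mathcal B}
 \psi\bigl(p^{-2j}\varphi(g)\bigr)\,dg.
\]
Partition the domain into finitely many small coordinate boxes, on each of
which the Haar density is constant. A box without critical points
contributes zero for large $j$. On the other boxes we use
\[
 \int_{(p^a\Z_p)^d}\psi(p^{-2j}Q(y))\,dy
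 =p^{-jd}\int_{(p^{a-j}\Z_p)^d}\psi(Q(y))\,dy.
\]
For large $j$ the last integral is a nonzero constant depending only on $Q$
and $\psi$ \cite{weil}. Hence $J_V(j)=\sum_d c_d(V)p^{-jd}$ for large $j$,
and this finite expansion is unique. As $G$ is adjoint, the identity is the
only critical point with $d=\dim G$. Consequently
$c_{\dim G}(V)=c_0/\vol V$, where $c_0\ne0$ does not depend on $V$. The
proposition follows.
\end{proof}

At two kinds of level the volume alone is enough.

\begin{lem}\label{lem:byvolume}
Let $V$ be a compact open subgroup of $G(\Q_p)$.

\textup{(i)} If $V$ has the same volume as an open pro-$p$ subgroup, then
$V$ is a pro-$p$ group.

\textup{(ii)} If $p\notin\Sigma_0$ and $\vol V\ge\vol\pi(\wt K_p)$, then $V$
is conjugate to a subgroup of $K_p$.
\end{lem}

\begin{proof}
(i) The volumes of two open pro-$p$ subgroups differ by a power of $p$, as
one sees by comparing both with their intersection. So the index in $V$ of
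a Sylow pro-$p$ subgroup is both a power of $p$ and prime to $p$.

(ii) We have $\abs{H^1(\Q_p,Z)}\le\abs Z^2$, and hence
$\vol\pi^{-1}(V)\ge\abs Z^{-2}\vol\wt K_p$. Let $x$ be a point of the
building fixed by $V$. Then $\pi^{-1}(V)$ lies in the parahoric subgroup
$\wt G_x$ of $\wt G(\Q_p)$. Let $n$ and $n_x$ be the numbers of absolute
positive roots of $G$ and of the reductive quotient at $x$. Give an Iwahori
subgroup volume one. The Bruhat decomposition yields
$\vol\wt K_p\ge p^n$ and $\vol\wt G_x\le\abs Wp^{n_x}$. Since
$p>\abs W\abs Z^2$, we get $n_x=n$, so $x$ is hyperspecial. The adjoint
group $G(\Q_p)$ is transitive on hyperspecial points \cite[2.5]{tits}.
\end{proof}

Principal levels require more. The next lemma may be compared with
Gerstenhaber's theorem on spaces of nilpotent matrices and its extension
to Lie algebras \cite{dkk}. We write $\beta(H)$ for $d\beta(H)$. For
$H\in\grg=\grg_0\otimes\Q_p$, the values $\beta(H)$ are those of a
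conjugate in $\grt$ of the semisimple part of $H$.

\begin{lem}\label{lem:chevalley}
Let $p\notin\Sigma_0$, and let $\Lambda\subset\grg$ be a $\Z_p$-lattice with
the same volume as $\grg_0$. Suppose that $\beta(H)$ is integral for all
$H\in\Lambda$ and $\beta\in\Omega$, and that for one $H_0\in\Lambda$ the
$\beta(H_0)$ have distinct residues. Then $\Lambda$ is $G(\Q_p)$-conjugate
to $\grg_0$.
\end{lem}

\begin{proof}
By Notation~\ref{notn:good}(i), the eigenvalues of $\ad H$ are integral for
$H\in\Lambda$. Hence $\kappa$ is integral on $\Lambda$, and the assumption
on the volume makes $\Lambda$ self-dual. Let $F$ be the maximal unramified
extension of $\Q_p$ and $R$ its valuation ring. Put
$\Lambda_R=\Lambda\otimes R$. The invariants $I_i$ take integral values on
$\Lambda$ and have degree less than $p$, so their coefficients with respect
to a basis of $\Lambda$ lie in $R$. By self-duality, their gradients
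$\nabla I_i$ are polynomial maps $\Lambda_R\to\Lambda_R$ with coefficients
in $R$.

We take $T$ to be the centralizer of $H_0$. The inertia group fixes the
residues of the $\beta(H_0)$ and therefore acts trivially on $\Omega$. So
$T$ splits over $F$. Moreover, $\alpha(H_0)$ is a unit for every root
$\alpha$. By Notation~\ref{notn:good}(iv), the vectors $\nabla I_i(H_0)$
form a basis of the unimodular lattice $\grt_R=X_*(T)\otimes R$. It follows
that $\Lambda_R=\grt_R\perp\Lambda'$ with
$\Lambda'\subset\bigoplus_\alpha\grg_\alpha$.

The map $\nabla I_i$ is $G$-equivariant. Its differential at $H_0$ thus
sends $[E,H_0]$ to $[E,\nabla I_i(H_0)]$, and it acts on $\grg_\alpha$ by
the scalar $\alpha(\nabla I_i(H_0))/\alpha(H_0)$. Taking linear
combinations, we see that for each $H\in\grt_R$ the operator acting on
$\grg_\alpha$ by $\alpha(H)/\alpha(H_0)$ preserves $\Lambda'$. These
operators separate the pairs $\pm\alpha$ modulo $p$. Hence $\Lambda'$ is an
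orthogonal sum of self-dual lattices in the hyperbolic planes
$\grg_\alpha\oplus\grg_{-\alpha}$. As $p$ is odd, each of them has a basis
of isotropic vectors. In terms of a Chevalley basis we obtain
\begin{equation}\label{eq:graded}
 \Lambda_R=\grt_R\oplus\bigoplus_\alpha Rp^{n_\alpha}e_\alpha,\qquad
 n_{-\alpha}=-n_\alpha.
\end{equation}

Write $E_\alpha=p^{n_\alpha}e_\alpha$ and
$u=\exp(-E_\alpha/\alpha(H_0))$. Then $\Ad(u)H_0=H_0+E_\alpha$ lies in
$\Lambda_R$. Repeating the argument at this element shows that $\Lambda_R$
is also graded by the spaces $\Ad(u)\grt$ and $\Ad(u)\grg_\delta$. Suppose
that $\delta$ and $\alpha+\delta$ are roots. The component of $E_\delta$ in
$\Ad(u)\grg_\delta$ is $\Ad(u)E_\delta$, so this vector lies in
$\Lambda_R$. Taking its component in $\grg_{\alpha+\delta}$ gives
$[E_\alpha,E_\delta]\in\Lambda_R$. The structure constants are units, and
therefore $n_{\alpha+\delta}\le n_\alpha+n_\delta$. The same inequality for
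$-\alpha$ and $-\delta$ forces equality.

Thus $\alpha\mapsto n_\alpha$ is given by a cocharacter of the adjoint
torus $T$, and \eqref{eq:graded} is the Lie lattice of a hyperspecial point
over $F$. This point is the only one fixed by the stabilizer of
$\Lambda_R$, so it is Galois invariant. It is then a hyperspecial point
over $\Q_p$, and we conclude by \cite[2.5]{tits}.
\end{proof}

\begin{prop}\label{prop:principal}
Let $p\notin\Sigma_0$ and $m\ge1$. A compact open subgroup $V$ with
$\nu_V=\nu_{K_p(p^m)}$ is conjugate to $K_p(p^m)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:volume} and Lemma~\ref{lem:byvolume}(i), the group
$V$ is pro-$p$ and has the volume of $K_p(p^m)$. Comparing supports gives
$\Phi(V)=\Phi(K_p(p^m))$. So $\beta(g)\equiv1\pmod{p^m}$ for $g\in V$ and
$\beta\in\Omega$. The eigenvalues of $\Ad g$ are principal units, and the
index of $\Z\Omega$ is prime to $p$. Hence these eigenvalues are also $1$
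modulo $p^m$. In particular $V$ is torsion-free.

A torsion-free $p$-adic analytic pro-$p$ group of dimension less than $p$
is saturable \cite{gsk}. By Lazard's correspondence, the logarithm maps $V$
bijectively onto a $\Z_p$-lattice $p^m\Lambda$ in $\grg$. Its Jacobian at
$g$ is the product of the units $\log a/(1-a^{-1})$ over the eigenvalues
$a\ne1$ of $\Ad g$. Since $\log K_p(p^m)=p^m\grg_0$, the lattices $\Lambda$
and $\grg_0$ have the same volume.

The multisets $\{\beta(H)\}_{\beta\in\Omega}$ that occur on $\Lambda$ are
the same as those that occur on $\grg_0$. The invariant polynomial
$\prod_{\beta\ne\beta'}(\beta-\beta')$ on $\grg_0$ is nonzero modulo $p$ and
has degree less than $p$, so it takes a unit value. Therefore
Lemma~\ref{lem:chevalley} applies, and after a conjugation
$\Lambda=\grg_0$. For $g\in V$, the element $g'=\exp(\log g)\in K_p(p^m)$
commutes with $g$. The quotient $g^{-1}g'$ has finite order and its
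eigenvalues are $1$ modulo $p$, so it is trivial. Hence $V=K_p(p^m)$.
\end{proof}

Combining these results with Proposition~\ref{prop:measure} and
Lemma~\ref{lem:sylow}(i), we obtain the following.

\begin{cor}\label{cor:local}
Let $\Gamma\backslash X$ and $\Gamma'\backslash X$ be isospectral members of
$\scrC$.
\begin{enumerate}[\upshape(i)]
\item If $\Gamma_p$ is pro-$p$, then $\Gamma'_p$ is conjugate to a subgroup
 of $P_p$.
\item If $p\notin\Sigma_0$ and $\Gamma_p\supseteq\pi(\wt K_p)$, then
 $\Gamma'_p$ is conjugate to a subgroup of $K_p$.
\item If $p\notin\Sigma_0$ and $\Gamma_p=K_p(p^m)$ with $m\ge1$, then
 $\Gamma'_p$ is conjugate to $K_p(p^m)$.
\end{enumerate}
\end{cor}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Take $S_0$ from Proposition~\ref{prop:type} with $\Sigma=\emptyset$.
Then $\Gamma=\Gamma(S,N)=\Gamma(U)$ is torsion-free. By strong
approximation,
\[
 U_p\cap\pi(\wt G(\Q_p))\subseteq\Gamma_p\subseteq U_p.
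\]
Thus parts (i), (ii) and (iii) of Corollary~\ref{cor:local} apply,
respectively, when $p\in S$, when $p\notin S$ and $p\nmid N$, and when
$p\mid N$. Let $\Gamma'\backslash X\in\scrC$ be isospectral to $M(S,N)$. By
Corollary~\ref{cor:conj}, a $G(\Q)$-conjugate of $\Gamma'$ is contained in
$\Gamma$. The covolumes are equal, so this inclusion is an equality.

(2) Here the Lie algebra of $\calG$ is absolutely simple. Let $M'$ be any
$X$-manifold isospectral to $M(S,N)$. In view of (1), it suffices to show
that $M'\in\scrC$. Prasad and Rapinchuk \cite[Section~10]{pra-rap} prove
that $M'$ is arithmetic, and that it is commensurable with $M(S,N)$ unless
the type of $\calG$ is $A_r$ $(r>1)$, $D_{2r+1}$, $D_4$ or $E_6$. Garibaldi
\cite{garibaldi} removed the exception $D_4$. This settles (a) and (b).

In case (c), let $H$ and $H'$ be the absolutely simple adjoint groups that
define the two manifolds. By \cite[Theorems~3 and~6]{pra-rap}, they are
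defined over the same field $k\subset\R$, and their Tits indices agree at
every place of $k$. In particular they become inner forms over the same
extension $L/k$. We check that $H\simeq H'$.

First let $H$ come from a quadratic form $q$ of dimension $n+1\ge6$, with
$n\equiv1\pmod4$. Then $H'$ comes from a central simple algebra with
orthogonal involution. At a finite place $q$ is isotropic, so the first
vertex of the Tits index is distinguished and the algebra splits. It also
splits at the real places, where $H'$ is compact or locally isomorphic to
$\mathrm{SO}(n,1)$. Hence $H'$ comes from a quadratic form with the same
discriminant and the same local Witt indices as $q$. This form is locally
similar to $q$, and hence similar to $q$ by \cite{ono}.

Next let $H$ come from a hermitian form over the CM-field $L$. The central
simple $L$-algebra defining $H'$ can only ramify over places of $k$ that
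split in $L$, and $H'$ is split at those places. So $H'$ also comes from a
hermitian form over $L$. After scaling, the two forms have the same
signatures. In even dimension their determinants agree, because the local
Witt indices do. In odd dimension we make them agree by a further totally
positive scaling. The forms are then isometric by Landherr's theorem.

(3) Arithmetic hyperbolic $3$-manifolds with the same set of lengths are
commensurable \cite{chlr}, so (1) applies.
\end{proof}

\section{Spectrally rigid covers when $\dim X\le3$}\label{sec:covers}

We now assume that $X$ has dimension $2$ or $3$ and curvature $-1$. Then
$G(\Q)=B^\times/k^\times$ and $\wt G(\Q)=B^1$ for a quaternion division
algebra $B$ over a number field $k\subset\C$. The eigenvalues of an element
of $B^\times/k^\times$ on the pure quaternions $B^0$ have the form
$1,\mu,\mu^{-1}$, and the same holds over each completion $k_v$. For
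$\gamma$ in a lattice we choose $\mu(\gamma)$ so that
$\abs{\mu(\gamma)}=e^{\ell(\gamma)}$.

For a place $v$ above $p$, let $O_v$ be the valuation ring of $k_v$. Choose
a lattice $\Lambda_v\subset B_v^0$ that is maximal among those on which the
reduced norm is integral. For $x,y\in B_v^0$ we have
\begin{equation}\label{eq:product}
 (1+x)(1+y)=(1+t)+x+y+\tfrac12[x,y],\qquad t=\tfrac12\Tr(xy).
\end{equation}
So for large $m$, the classes of the elements $1+x$ with $x\in p^m\Lambda_v$
form a compact open subgroup $U_v(m)$ of $B_v^\times/k_v^\times$. These
subgroups shrink to the identity as $m$ grows. The following lemma is a
variant of the local conjugation theorem of \cite{katz-mcr}. The use of
maximal lattices makes it valid at dyadic and ramified places.

\begin{lem}\label{lem:quaternion}
Let $m$ be large. An open subgroup $V$ of $B_v^\times/k_v^\times$ is
conjugate to a subgroup of $U_v(m)$ if and only if
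$\mu\equiv1\pmod{2p^m}$ for all of its elements.
\end{lem}

\begin{proof}
An element of trace zero has $\mu=-1$ and fails the congruence. Any other
element is represented by a unique $1+x$ with $x\in B_v^0$, and it has
$\mu=(1+s)/(1-s)$ with $s^2=-\Nr(x)$. The congruence is therefore
equivalent to $\Nr(x)\in p^{2m}O_v$. This proves that it is necessary.

Conversely, suppose that it holds on $V$, and let $1+x$ and $1+y$ represent
elements of $V$. Taking norms in \eqref{eq:product} gives
$(1+t)^2\equiv1\pmod{p^{2m}}$. The class of $1-y$ is inverse to that of
$1+y$, so also $(1-t)^2\equiv1\pmod{p^{2m}}$. Hence $4t\in p^{2m}O_v$, and
$1+t/2$ is a unit. From $(1+t)^2-1=2t(1+t/2)$ we now get
$\Tr(xy)=2t\in p^{2m}O_v$. Thus the reduced norm is integral on the
$O_v$-span of all the elements $p^{-m}x$. This span has full rank, so it
lies in a maximal lattice. All maximal lattices are isometric
\cite[91:2]{omeara}, and every isometry of $B_v^0$ is, up to sign, a
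conjugation by $B_v^\times$.
\end{proof}

\begin{lem}\label{lem:mu}
Let $\Gamma\backslash X$ and $\Gamma'\backslash X$ be isospectral members of
$\scrC$, and suppose that $\Gamma_q$ is pro-$q$ for two primes $q$. For each
generic $\gamma'\in\Gamma'$ there exists $\gamma\in\Gamma$ such that
$\mu(\gamma')$ equals $\mu(\gamma)$ or $\overline{\mu(\gamma)}$.
\end{lem}

\begin{proof}
Choose $\gamma$ with $\ell(\gamma)=\ell(\gamma')$, and write $\mu$ and
$\mu'$ for the two eigenvalues. In dimension two they are equal. In
dimension three we have $\mu\bar\mu=\mu'\bar\mu'$. Let $E$ be the Galois
closure of $k$. The absolute Galois group of $E$ sends each of
$\mu,\bar\mu,\mu',\bar\mu'$ to itself or to its inverse. So these four
numbers are nonzero eigenvectors in $\overline\Q^\times\otimes\Q$. Since
$\gamma'$ is generic, $\mu'$ and $\bar\mu'$ belong to different characters.
Comparing eigencomponents shows that $\mu'=\zeta\mu$ or
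$\mu'=\zeta\bar\mu$ for a root of unity $\zeta$. By
Corollary~\ref{cor:local}(i), all four numbers are $1$ modulo every prime
above either $q$. The order of $\zeta$ is thus a power of two different
primes, and $\zeta=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covers}]
Let the fundamental group of $M$ contain the image of
$\{x\in\calO^1\mid x\equiv1\bmod a\calO\}$, where $\calO$ is a maximal order
and $a\ge1$. We use $\calO$ to define the groups $K_p$. Let $\Sigma$ consist
of $\Sigma_0$ and the prime divisors of $a$. Take
$U_\Sigma=\prod_vU_v(m)$, where $v$ runs over the places above $\Sigma$ and
$m$ is large.

The square classes of $k$ with even valuation away from $\Sigma$ form a
finite group. Choose $S$ as in Proposition~\ref{prop:type}, and so large
that no nontrivial class in this group is a square at every place above
$S$. Let $U$ be given by \eqref{eq:U}, with $N=1$ and $P_p\subset K_p$. The
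reduced norm of an element of $\Gamma(U)$ has even valuation away from
$\Sigma$ and is a square above $S$. Hence $\Gamma(U)\subset\pi(B^1)$.

Let $x\in B^1$ with $\pi(x)\in\Gamma(U)$. At a place $v$ above $\Sigma$ we
can write
\[
 x=\epsilon_v(x)\,\frac{1+y}{\sqrt{1+\Nr(y)}},\qquad y\in p^m\Lambda_v,
 \quad\epsilon_v(x)=\pm1,
\]
where the square root is the one close to $1$. Each $\epsilon_v$ is a
homomorphism. Let $\Gamma\subseteq\Gamma(U)$ be the image of their common
kernel. As $m$ is large, the elements of this kernel lie in $\calO^1$ and
are $1$ modulo $a\calO$. So $\Gamma\backslash X$ is a finite cover of $M$.
Since $\Tr(x)^2=\mu+2+\mu^{-1}$, an element of $\Gamma(U)$ lies in $\Gamma$
if and only if
\begin{equation}\label{eq:sign}
 \text{some square root of }\mu+2+\mu^{-1}\text{ is congruent to }2
 \text{ modulo }\prod_{p\in\Sigma}p^3
\end{equation}
in the ring of algebraic integers. This condition is unchanged when $\mu$
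is replaced by $\bar\mu$.

Let $\Gamma'\backslash X$ be isospectral to $\Gamma\backslash X$, and
arithmetic if $\dim X=3$. As in the proof of Theorem~\ref{thm:main}, it
belongs to $\scrC$, so we may assume $\Gamma'\subset G(\Q)^+$. For
$p\notin\Sigma$, strong approximation and Corollary~\ref{cor:local} show
that $\Gamma'_p$ is conjugate to a subgroup of $U_p$. For $p\in\Sigma$,
Lemma~\ref{lem:mu} shows that $\mu(\gamma')\equiv1\pmod{2p^m}$ at all places
above $p$ whenever $\gamma'$ is generic. Generic elements are dense in
$\Gamma'_p$ by Lemma~\ref{lem:generic}. Hence Lemma~\ref{lem:quaternion}
conjugates $\Gamma'_p$ into $U_p$ in this case too.

By Corollary~\ref{cor:conj}, we may now assume that
$\Gamma'\subseteq\Gamma(U)$. Every generic element of $\Gamma'$ satisfies
\eqref{eq:sign} by Lemma~\ref{lem:mu}, and so lies in $\Gamma$. Since
$\Gamma'\cap\Gamma$ has finite index in $\Gamma'$, Lemma~\ref{lem:generic}
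gives $\Gamma'\subseteq\Gamma$. The covolumes agree, and therefore
$\Gamma'=\Gamma$.
\end{proof}

\end{document}
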